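\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem*{thmunb}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P_0}
\newcommand{\WW}{\mathcal W}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\II}{\mathfrak I}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ls}{\lesssim}
\newcommand{\lss}{\lesssim_*}
\newcommand{\rd}{\partial}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Late-time tails for self-gravitating charged scalar fields and the nonlinear stability of sub-extremal Reissner--Nordstr\"om black holes}
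\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every sub-extremal Reissner--Nordstr\"om black hole of non-zero charge is asymptotically stable as a solution of the spherically symmetric Einstein--Maxwell--charged scalar field system, for every value of the coupling constant $q$. We determine the late-time tail of the scalar field, which depends on the final charge $e$, and show that its coefficient is non-zero for an open and dense set of data. This establishes the charged analogue of Price's law, predicted by Hod and Piran, for the fully coupled system. It follows that generic perturbations have a singular Cauchy horizon.

The same asymptotics hold for solutions of any size that converge to a sub-extremal Reissner--Nordstr\"om black hole. No rate of convergence is assumed if $|qe|<\frac12$, and any rate faster than all powers of $1/\log$ suffices otherwise. One ingredient is a monotone current which gives spherically symmetric mode stability in the full sub-extremal range, despite superradiance.
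\end{abstract}

\section{Introduction}

The Einstein--Maxwell--charged scalar field system couples a Lorentzian metric $g$, an electromagnetic field $F=dA$ and a massless complex scalar $\phi$:
\begin{equation}\label{EMCSF}\tag{EMCSF}
\begin{gathered}
\mathrm{Ric}_{\mu\nu}=2\Big(F_{\mu\lambda}F_\nu{}^\lambda-\tfrac14g_{\mu\nu}F_{\lambda\sigma}F^{\lambda\sigma}\Big)+2\Re\big(D_\mu\phi\overline{D_\nu\phi}\big),\\
\nabla^\mu F_{\mu\nu}=q\,\Im(\bar\phi D_\nu\phi),\qquad g^{\mu\nu}D_\mu D_\nu\phi=0.
\end{gathered}
\end{equation}
Here $D=\nabla+iqA$ and $q\in\R\setminus\{0\}$. In spherical symmetry this is a standard model of gravitational collapse, in which charge stands in for angular momentum \cite{Kom}. The Reissner--Nordstr\"om black holes of mass $M$ and charge $e$ solve it with $\phi=0$.

Hod and Piran \cite{HP} predicted that a charged field decays outside such a black hole at a rate that depends on $qe$. Gajic and Van de Moortel \cite{GV} derived this rate in a scale-invariant model on Minkowski spacetime. They conjectured it for the linear equation on a black hole, and raised the same question for \eqref{EMCSF}. The conjecture for \eqref{EMCSF} is stated in \cite{V18}, and it underlies the work \cite{V18,V21} on strong cosmic censorship in this model. We prove it here, with the corrections that are necessary when $|qe|\ge\frac12$.

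\begin{thmunb}[Rough version]
Let $q\ne0$. Small spherically symmetric perturbations of a sub-extremal Reissner--Nordstr\"om black hole of non-zero charge converge, under \eqref{EMCSF}, to a nearby member $(M,e)$ of the same family. Let $\beta=\sqrt{1-4q^2e^2}$. For generic data, the scalar field behaves as follows on the event horizon $\mathcal H^+$ and on null infinity $\mathcal I^+$:
\[
\begin{array}{lll}
|qe|<\frac12:&|\phi|_{\mathcal H^+}\sim v^{-1-\beta},&|r\phi|_{\mathcal I^+}\sim u^{-\frac{1+\beta}2},\\[2pt]
|qe|=\frac12:&|\phi|_{\mathcal H^+}\sim v^{-1}(\log v)^{-2},&|r\phi|_{\mathcal I^+}\sim u^{-\frac12}(\log u)^{-1},\\[2pt]
|qe|>\frac12:&|\phi|_{\mathcal H^+}\sim v^{-1}\Pi_1(\log v),&|r\phi|_{\mathcal I^+}\sim u^{-\frac12}\Pi_2(\log u),
\end{array}
\]
where $\Pi_1,\Pi_2$ are periodic and not identically zero.
\end{thmunb}

\paragraph{Large data, and what is left open.}
The asymptotics do not require small data. Theorem~\ref{thm1} applies to every solution that settles down to a sub-extremal Reissner--Nordstr\"om black hole in the sense of Definition~\ref{def.settle}. Theorem~\ref{thm2} shows that settling down is an open condition. We do not prove that a given large solution settles down, and we do not treat the final states $e=0$ and $|e|=M$.

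\paragraph{Outline of the introduction.}
Section~\ref{s.precise} contains the precise statements. Section~\ref{s.previous} describes earlier work, and Section~\ref{s.ideas} explains the proof.

\subsection{Precise statement of the main results}\label{s.precise}

\paragraph{Set-up of the initial data.}
We write
\[
g=-\Omega^2du\,dv+r^2d\sigma_{\mathbb S^2},\qquad F=\frac{Q\Omega^2}{2r^2}du\wedge dv,\qquad\psi=r\phi,
\]
and define the renormalized mass $\varpi$ by
\[
H:=g(\nabla r,\nabla r)=1-\frac{2\varpi}r+\frac{Q^2}{r^2}.
\]
Fix radii $0<r_*<R$. Data are posed on the two null cones that leave a sphere of radius $R$. On the ingoing cone $r\in[r_*,R]$, and on the outgoing cone $r\in[R,\infty)$.

\begin{defn}
A \emph{data set} is a triple $\dd=(\varpi_0,Q_0,\psi_0)$. The numbers $\varpi_0,Q_0$ are the values of $\varpi,Q$ on the initial sphere. The function $\psi_0:[r_*,\infty)\to\C$ gives $\psi$ on the two cones, in a gauge in which $A$ restricts to zero on them. It is continuous, smooth on $[r_*,R]$ and on $[R,\infty)$, and
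\[
\|\psi_0\|_{\rm data}:=\sup_r\big(|\psi_0|+r^2|\rd_r\psi_0|\big)<\infty.
\]
We require the supremum of the Hawking mass $\varpi-Q^2/2r$ over the outgoing cone to be less than $R/10$. The topology is given by the norm $|\varpi_0|+|Q_0|+\|\psi_0\|_{\rm data}$.
\end{defn}

The condition on the mass is open, and only says that the initial sphere has been placed far enough out. It makes the curve $\Gamma_R=\{r=R\}$ timelike. We normalize the null coordinates by requiring that $u=v$ and $\rd_vr=H$ on $\Gamma_R$, with $u=v=1$ on the initial sphere. With $x_\pm=\max(\pm x,0)$, set
\[
t=u+v,\qquad x=v-u,\qquad\tau=\min(u,v),\qquad\rho=1+x_+,\qquad\RR=\frac{\rho}{\tau v}.
\]
The weight $\RR$ corresponds to the function $r/(uv)$ of \cite{GV}. Note that $\tau+\rho=v+1$ and $\RR\le1/\tau$.

\begin{defn}\label{def.settle}
The solution \emph{settles down} to $(M,e)$, where $0<|e|<M$, if it is defined for all $(u,v)\in[1,\infty)^2$, with $\inf r>r_*$ and $\varpi,Q$ bounded there, and if
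\[
\sup_{\tau\ge\tau_1}\big(|\varpi-M|+|Q-e|\big)\to0\qquad\text{as }\tau_1\to\infty.
\]
If $|qe|\ge\frac12$, we also require this supremum to be $O((\log\tau_1)^{-n})$ for every $n$. We denote by $\mathcal S$ the set of data whose solution settles down.
\end{defn}

For such a solution $[1,\infty)^2$ is the black hole exterior, $\mathcal H^+=\{u=\infty\}$ and $\mathcal I^+=\{v=\infty\}$; see Section~\ref{s.proof}.

\paragraph{The final black hole.}
Let $a=qe$. The symmetry $(\phi,A)\mapsto(\bar\phi,-A)$ lets us assume $a>0$. Put
\[
\beta=\sqrt{1-4a^2}\in[0,1)\cup i(0,\infty),\qquad p_\pm=\frac{1\pm\beta}2,\qquad p=\Re p_+\in[\tfrac12,1).
\]
Let $r_-<r_+$ be the roots of $H_0(r)=1-2M/r+e^2/r^2$, and define $r_0(x)$ by $r_0'=H_0(r_0)$, $r_0(0)=R$. Let $h(x)$ be the static solution of the linearized equation for $\psi$ that is regular at the future horizon (Section~\ref{s.low}). It has no zeros, and $|h|\to1$ as $x\to-\infty$.

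\paragraph{The main theorems.}

\begin{theo}[Late-time tails]\label{thm1}
Let $\dd\in\mathcal S$. There are $\alpha>0$ and $\II=\II[\dd]\in\C$ such that the following holds.
\begin{enumerate}[\rm(i)]
\item Throughout the exterior,
\[
|r\phi|\ls\RR^p,\qquad|\varpi-M|+|Q-e|\ls\tau^{-2p},\qquad|r/r_0-1|+|\Omega^2-4H_0(r_0)|\ls\tau^{-1}.
\]
\item Use the gauge \eqref{gauge}, and let $\mathfrak c,\mathfrak c'$ denote $\II$ times non-zero constants that depend only on $M,e,q,R$.
\begin{enumerate}[\rm(a)]
\item If $a<\frac12$, then throughout the exterior
\[
r\phi=\mathfrak c\,h(x)\,\tau^{-p+ia}v^{-p-ia}+O(\tau^{-\alpha}\RR^p).
\]
\item If $a>\frac12$, there is $\xi=\xi(M,e,q)$ with $|\xi|<e^{-\pi|\beta|/2}$ such that
\begin{align*}
r\phi&=\frac{\mathfrak c\,h(x)}v\sum_{n\ge1}\frac{\xi^{n-1}v^{-n\beta}}{\Gamma(-n\beta)}+O(v^{-1-\alpha}),\\
|r\phi|_{\mathcal I^+}&=u^{-\frac12}\Big|\mathfrak c'\sum_{n\ge0}\frac{\xi^nu^{-n\beta}}{\Gamma(p_-+ia-n\beta)}\Big|+O(u^{-\frac12-\alpha}).
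\end{align*}
\item If $a=\frac12$, then
\[
r\phi=\frac{\mathfrak c\,h(x)+O(1/\log v)}{v\log^2v},\qquad|r\phi|_{\mathcal I^+}=\frac{|\mathfrak c'|+O(1/\log u)}{u^{1/2}\log u}.
\]
\end{enumerate}
In {\rm(b)} and {\rm(c)} the first formula is uniform on each region of bounded $r$, up to the horizon.
\item On $\mathcal H^+$ we have $D_v\phi=\frac{2ia}{r_+}\phi+O(v^{-2p-\alpha})$.
\end{enumerate}
\end{theo}

\begin{theo}[Nonlinear stability]\label{thm2}
The set $\mathcal S$ is open. In particular, it contains a neighbourhood of the Reissner--Nordstr\"om data $(M_0,e_0,0)$ whenever $0<|e_0|<M_0<R/10$ and $r_*<r_+(M_0,e_0)$. The final parameters are continuous on $\mathcal S$. For each $s\in(\frac14,\frac12)$, with locally uniform constants,
\[
|r\phi|\ls\|\psi_0\|_{\rm data}\,\RR^s,\qquad|\varpi-M|+|Q-e|\ls\|\psi_0\|_{\rm data}^2\,\tau^{1-4s}.
\]
\end{theo}

\begin{theo}[Genericity]\label{thm3}
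The set $\{\dd\in\mathcal S:\II[\dd]\neq0\}$ is open and dense in $\mathcal S$.
\end{theo}

Theorems~\ref{thm1} and \ref{thm2} also cover small, compactly supported scalar perturbations of Reissner--Nordstr\"om Cauchy data. One takes the outgoing cone outside the support and uses Cauchy stability to reach the ingoing cone. Together with the interior results of Van de Moortel, the theorems have the following consequence.

\begin{cor}\label{cor}
If $\dd\in\mathcal S$ and $\II[\dd]\ne0$, then a non-empty Cauchy horizon emanates from timelike infinity, and the curvature blows up on it near timelike infinity. This is the case for an open and dense set of data near every sub-extremal Reissner--Nordstr\"om black hole of non-zero charge, for every $q\ne0$.
\end{cor}

\subsection{Previous works on late-time tails}\label{s.previous}

\paragraph{Neutral fields.}
For $q=0$, Dafermos and Rodnianski \cite{DR} proved the upper bounds of Price's law for the coupled system with large data. Luk and Oh \cite{LO} proved generic lower bounds and deduced strong cosmic censorship; see also \cite{Gau}. The extremal case is treated in \cite{AKU}, and precise linear asymptotics were obtained in \cite{AAG}.

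\paragraph{Charged fields on a fixed background.}
The heuristics and numerics go back to \cite{HP}. Van de Moortel \cite{V22} proved decay for the spherically symmetric Maxwell--charged scalar field system on a fixed Reissner--Nordstr\"om metric, when the charge is small. The flat model is solved in \cite{GV} for $|qe|<\frac12$.

The closest work is that of Gajic \cite{GaI,GaII} on the \emph{linear} charged wave equation on Reissner--Nordstr\"om, without symmetry. He obtains precise tails if $|qe|$ is small or the black hole is near-extremal or extremal. For other parameters his result is conditional on mode stability, which he leaves open. The profiles in Theorem~\ref{thm1}, including the log-periodic series and the logarithmic corrections, were first found in \cite{GaII}. We show that they persist for \eqref{EMCSF}, for all sub-extremal parameters with $e\ne0$. Our proof does not use the results of \cite{GaI,GaII}.

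\subsection{Key ideas of the proof}\label{s.ideas}

\begin{enumerate}[(A)]
\item \emph{Mode stability.} At a superradiant frequency $\omega$, the local frequency $\omega-a/r$ vanishes at exactly one radius. We construct two monotone currents, one starting from the horizon and one from infinity, which force opposite signs on $\rd_r|\psi|^2$ at that radius (Section~\ref{s.mode}). This is in the spirit of classical monotonicity results for the modulus of solutions of second order equations \cite{Har}.
\item \emph{The Green's function.} We bound the retarded Green's function pointwise and find its leading term (Sections~\ref{s.low}--\ref{s.duhamel}). The method is matching at low frequency, as in \cite{HP}, made rigorous with Jost solutions, as in \cite{DSS}. Since the final charge is not known in advance, the bounds have to be uniform across $a=\frac12$. We achieve this at the cost of logarithms.
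\item \emph{The nonlinear problem.} In our coordinates $\psi$ solves a wave equation with flat principal part. Energy fluxes and the red-shift, used as in \cite{DR}, show that its coefficients converge as fast as $\varpi$ and $Q$ do (Section~\ref{s.geom}). Any modest rate then absorbs the logarithms and improves itself (Section~\ref{s.decay}).
\item \emph{Genericity.} The coefficient $\II$ is a spacetime integral against $h$. Following an idea of \cite{LO}, we perturb the data far away, where $h$ is large (Section~\ref{s.generic}).
\end{enumerate}

\section{Geometric preliminaries and equations}

\subsection{The equations in double null coordinates}

Let
\[
\lambda=\rd_vr,\qquad\nu=\rd_ur,\qquad\kappa=-\frac{\Omega^2}{4\nu},\qquad\gamma=\frac{\Omega^2}{4\lambda},\qquad K=\frac2{r^2}\Big(\varpi-\frac{Q^2}r\Big).
\]
Then $\lambda=\kappa H$ and $\nu=-\gamma H$, and $\kappa=\gamma=1$ on $\Gamma_R=\{x=0\}$. The system \eqref{EMCSF} implies the following equations (see \cite{Kom,V18}):
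\begin{gather}
\rd_v\nu=\kappa K\nu,\qquad\rd_u\log\kappa=\frac{r|D_u\phi|^2}\nu,\qquad\rd_v\log\gamma=\frac{r|D_v\phi|^2}\lambda,\label{e.geom}\\
\rd_vQ=qr^2\Im(\phi\overline{D_v\phi}),\qquad\rd_uQ=-qr^2\Im(\phi\overline{D_u\phi}),\label{e.Q}\\
\rd_v\varpi=\frac{r^2}{2\kappa}|D_v\phi|^2+\frac{Q\rd_vQ}r,\qquad\rd_u\varpi=-\frac{r^2}{2\gamma}|D_u\phi|^2+\frac{Q\rd_uQ}r,\label{e.mass}\\
D_uD_v\psi=(iE-V)\psi,\qquad D_vD_u\psi=-(iE+V)\psi,\label{e.wave}
\end{gather}
where
\[
E=\frac{\kappa|\nu|qQ}{r^2},\qquad V=\frac{\kappa|\nu|K}r,\qquad q\,dA=2E\,du\wedge dv.
\]
The quantity $Y=rD_u\phi/\nu$ satisfies the red-shift equation
\begin{equation}\label{e.red}
D_vY+\kappa KY=-D_v\phi+\frac{iq\kappa Q}r\phi.
\end{equation}

\subsection{Local theory and monotonicity}\label{s.local}

We use local existence and $C^1$ Cauchy stability on compact sets for the characteristic problem. We also use Kommemi's extension principle \cite[Theorem 1.8]{Kom}. It says that a solution on a characteristic rectangle minus its future vertex extends to that vertex if its spacetime volume is finite and $r$ is bounded above and away from zero.

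Consider a solution on a square $[1,v_f]^2$. By Raychaudhuri's equations, $\nu/\Omega^2$ is non-increasing in $u$ and $\lambda/\Omega^2$ is non-increasing in $v$. Hence $\nu<0$. By \eqref{e.mass}, the Hawking mass is non-increasing in $u$ where $H>0$. Therefore
\[
H>\tfrac45,\quad\kappa\ge1,\quad\lambda>\tfrac45\qquad\text{for }x\ge0.
\]
Every outgoing ray of the square meets $\Gamma_R$, so $\lambda>0$ and $H>0$ for $x\le0$ as well. In that region $\kappa\le1$. For a solution that settles down, letting $v\to\infty$ and then $u\to\infty$ shows that $M\le R/10$.

\subsection{The reference operator and the gauge choice}

From now on $(M,e)$ ranges over a compact subset $\mathcal K$ of $\{qe>0,\ |e|<M\le R/9\}$. On Reissner--Nordstr\"om, $E$ and $V$ are
\[
E_0=\frac{aH_0(r_0)}{r_0^2},\qquad V_0=\frac{(H_0\rd_rH_0)(r_0)}{r_0}>0.
\]
In the gauge $qA=\frac a{r_0}dt$, whose covariant derivative we call $D^0$, the equation for $\psi$ is $\PP\psi=0$, where
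\[
\PP=\Big(\rd_t+\frac{ia}{r_0}\Big)^2-\rd_x^2+V_0=D^0_uD^0_v-iE_0+V_0=D_v^0D_u^0+iE_0+V_0.
\]
Fix $c\in(0,1)$ such that $\rd_rH_0\ge10c$ on $[r_+,R]$. Then $E_0,V_0=O(e^{10cx})$ for $x\le0$. Define a weight and a measure on the $x$-axis by
\[
w=e^{cx}\ \ (x\le0),\qquad w=\rho^{-2}\ \ (x\ge0),\qquad\mu=w\,dx+\delta_0.
\]

For a nonlinear solution on $[1,v_f]^2$, with $v_f\le\infty$, we choose the gauge
\begin{equation}\label{gauge}\tag{G}
qA=\frac a{r_0}dt+\begin{cases}b\,du,&x>0,\\b\,dv,&x<0,\end{cases}\qquad
b=\begin{cases}2\int_v^{v_f}(E-E_0)(u,v')\,dv',&x\ge0,\\b(v,v)+2\int_v^u(E-E_0)(u',v)\,du',&x\le0.\end{cases}
\end{equation}
This form has the right curvature, and its component tangent to $\Gamma_R$ is continuous. It is therefore reached by a Lipschitz gauge transformation, which is unique if $\psi(1,1)=\psi_0(R)$ is preserved by taking it to be the identity at $(1,1)$. Since $D_u\psi$ and $D_v\psi$ are continuous, $\rd_x\psi$ jumps by $ib\psi$ across $x=0$. So \eqref{e.wave} becomes
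\begin{equation}\label{e.source}
\PP\psi=-ib\psi\,\delta_0(x)-(V-V_0)\psi+\begin{cases}i(E-E_0)\psi-ibD_v\psi,&x>0,\\-i(E-E_0)\psi-ibD_u\psi,&x<0.\end{cases}
\end{equation}
Let $\chi$ be smooth, equal to $0$ on a neighbourhood of $(-\infty,1]$ and equal to $1$ on $[2,\infty)$. Let $G(t-t',x,x')$ be the retarded Green's function of $\PP$. Duhamel's formula reads
\begin{equation}\label{e.duhamel}
\chi(u)\chi(v)\psi=G*\FF:=\iint G\,\FF(t',x')\,dt'dx',\qquad\FF:=\PP\big(\chi(u)\chi(v)\psi\big).
\end{equation}

\section{Main results}

Sections~\ref{s.jost}--\ref{s.duhamel} are linear. There we write $r$ for $r_0(x)$ and treat $a$ as an independent parameter in a compact subset of $(0,\infty)$. Constants are uniform in $(M,e,a)$ unless we say that the parameters are fixed. The notation $A\lss B$, or $A=O_*(B)$, means $|A|\le C\ell^CB$. Here $\ell=\log(2+1/|z|)$ in estimates at frequency $z$, and $\ell=\log(2+T)$ in estimates at time $T$.

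\subsection{Jost solutions}\label{s.jost}

The function $e^{zt}f(x)$ is annihilated by $\PP$ if and only if
\begin{equation}\label{ode}
f''=(\zeta^2+V_0)f,\qquad\zeta=z+\frac{ia}r.
\end{equation}
Note that $\zeta'=-iE_0$. For a small $c_1\in(0,c/10]$, to be chosen below, let
\[
\Lambda=\{z\ne0:\Re z\ge-c_1\min(1,|\Im z|)\},\qquad\sigma=\max(0,-\Re z).
\]
Let $\Theta$ be the primitive of $\zeta$ with $\Theta=zx+ia\log r+O(1/r)$ at infinity. Set $f_H=e^\Theta m_H$ and $f_I=(2z)^{-ia}e^{-\Theta}m_I$, where
\begin{align}
m_H(x)&=1+\int_{-\infty}^x\Big(\int_y^xe^{-2(\Theta(y')-\Theta(y))}dy'\Big)(V_0+iE_0)(y)\,m_H(y)\,dy,\label{volH}\\
m_I(x)&=1+\int_x^\infty\Big(\int_x^ye^{-2(\Theta(y)-\Theta(y'))}dy'\Big)(V_0-iE_0)(y)\,m_I(y)\,dy.\label{volI}
\end{align}
In \eqref{volI} the path follows the real axis until $r\ge\max(R,C_0/|z|)$, where $C_0$ is large. It then follows the ray $r+e^{\mp i\pi/4}\R_+$ in the complex $r$-plane, for $\pm\Im z\ge0$. We write
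\[
[f_1,f_2]=f_1'f_2-f_1f_2',\qquad W=[f_H,f_I],\qquad\|f\|=|f|+r|\rd_rf|.
\]

\begin{lemma}\label{l.jost}
For $z\in\Lambda$, the functions $f_H,f_I$ solve \eqref{ode}. They are holomorphic in $z$ and continuous in the parameters. Moreover $m_H$ is holomorphic for $|z|\le c_1$, and bounded there uniformly in $x\le0$.
\begin{enumerate}[\rm(i)]
\item For large $|z|$,
\[
m_H=1+O(e^{2\sigma x_+}/|z|),\qquad m_I=1+O(e^{2\sigma x_-}/|z|),\qquad W=(2z)^{-ia}(2z+O(1)).
\]
\item For bounded $|z|$,
\[
|e^{-zx}f_H|\lss e^{2\sigma x_+}\min(\rho,|z|^{-1})^p,\qquad|e^{zx}f_I|\lss(1+x_-)e^{2\sigma x_-}\min(1,|z|\rho)^{1-p}.
\]
For fixed parameters with $\beta\ne0$, these bounds hold without logarithms.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\le0$ and $\Re z\ge-c_1$, the kernel of \eqref{volH} is $O(e^{cy})$, so Volterra iteration converges. On the complex ray $|r|\ge9M$, and hence $|\arg H_0|\le\frac14$. For $C_0$ large this gives $\Re(\zeta\,dx)\gtrsim|z||dx|$ along the ray. The inner integral in \eqref{volI} is then $O(1/|z|)$, and iteration yields
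\begin{equation}\label{mI}
m_I=1+O\Big(\frac1{|z|r}\Big),\qquad m_I'=O\Big(\frac1{|z|r^2}\Big)\qquad\text{for }r\ge\max(R,C_0/|z|).
\end{equation}
The two choices of ray agree near $z>0$ by Cauchy's theorem. Both solutions extend to all $x$ by \eqref{ode}.

For large $|z|$, integration by parts shows that the inner integrals over a real interval of length $d$ are $O(e^{2\sigma d}/|z|)$. Iterating for $e^{-2\sigma x_+}m_H$ and $e^{-2\sigma x_-}m_I$ gives the first two claims in (i). It also gives $m_H'(0),m_I'(0)=O(1)$, and the third claim follows.

For bounded $|z|$, we estimate an arbitrary solution $f$ in three regions.

\emph{The region $x\le0$.} Here \eqref{ode} is an exponentially small perturbation of $f''=(z+ia/r_+)^2f$. Hence
\begin{equation}\label{prop.hor}
|f(x)|\ls(1+|x|)e^{|\Re z||x|}\|f\|(R).
\end{equation}

\emph{The region $r\ge\max(R,C_0/|z|)$.} The quantities $P_\pm=f'\mp\zeta f$ satisfy
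\begin{equation}\label{Ppm}
P_\pm'=\mp\zeta P_\pm+(V_0\pm iE_0)f.
\end{equation}
Since $f=(P_--P_+)/2\zeta$, the coefficients of the coupling terms have integral $O(1)$. So $|P_+|+|P_-|$ changes by a factor of at most $Ce^{|\Re z|d}$ over a distance $d$.

\emph{The region $R\le r\le C_0/|z|$.} Here
\begin{equation}\label{euler}
r^2\rd_r^2f+a^2f=O(|z|r+1/r)\|f\|.
\end{equation}
The left side has characteristic exponents $p_\pm$. We claim that, for $r_1\le r_2$ in this region,
\begin{equation}\label{prop.euler}
\|f\|(r_2)\lss(r_2/r_1)^p\|f\|(r_1),\qquad\|f\|(r_1)\lss(r_1/r_2)^{1-p}\|f\|(r_2).
\end{equation}
Without the right side of \eqref{euler}, this holds with the factor $\ell_0=\min(\ell,1+1/|\beta|)$. On the interval $\ell_0\le r\le1/(\ell_0|z|)$, the integral of $|z|r+1/r$ in $\log r$ is $O(1/\ell_0)$, so Gr\"onwall's inequality applies. The two remaining intervals have length $O(1+|\log\ell_0|)$ in $\log r$, and they cost a power of $\ell_0$. This proves the claim.

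Part (ii) follows by propagating $f_H$ from $x=0$, and $f_I$ from the region in \eqref{mI}.
\end{proof}

\subsection{A monotone current and mode stability}\label{s.mode}

\begin{prop}\label{p.mode}
If $\Re z\ge0$ and $z\ne0$, then $W(z)\neq0$.
\end{prop}

\begin{proof}
Suppose that $f=f_H$ is a multiple of $f_I$. Write $z=\ep-i\omega$ and $k=\omega-a/r$, so that $\zeta=\ep-ik$ and $k'=E_0>0$. Integrating $(\Im\bar ff')'=-2\ep k|f|^2$ gives
\[
\omega|f|^2(+\infty)+\Big(\omega-\frac a{r_+}\Big)|f|^2(-\infty)+2\ep\int k|f|^2dx=0.
\]
If $\omega\notin(0,a/r_+)$, the three terms have the same sign and are not all zero. So we may assume that $k$ vanishes at $r_c=a/\omega>r_+$. Define
\[
\theta=-\frac k{E_0}=\frac r{H_0}\Big(1-\frac r{r_c}\Big),\qquad\JJ_\pm=\Re(\bar fP_\pm)-\theta|P_\pm|^2.
\]
From \eqref{Ppm} and $f'=P_\pm\pm\zeta f$ we obtain
\begin{align*}
(\Re\bar fP_\pm)'&=|P_\pm|^2+V_0|f|^2\mp2k\Im(\bar fP_\pm),\\
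(|P_\pm|^2)'&=\mp2\ep|P_\pm|^2+2V_0\Re(\bar fP_\pm)\pm2E_0\Im(\bar fP_\pm).
\end{align*}
The choice of $\theta$ cancels the imaginary parts, and therefore
\begin{equation}\label{current}
\JJ_\pm'=\big(1-\theta'-\theta^2V_0\pm2\ep\theta\big)|P_\pm|^2+V_0|f-\theta P_\pm|^2.
\end{equation}
Using $r\rd_rH_0/H_0=\frac{r_+}{r-r_+}+\frac{r_-}{r-r_-}$, we compute
\begin{equation}\label{positive}
1-\theta'-\theta^2V_0=\frac r{r_c}\Big[2-\frac{r_+(r-r_c)}{r_c(r-r_+)}-\frac{r_-(r-r_c)}{r_c(r-r_-)}\Big].
\end{equation}
This is positive for $r>r_+$, because $r_\pm<r_c$ makes each fraction less than $1$. Since $\theta$ has the sign of $r_c-r$, the current $\JJ_+$ is strictly increasing on $(r_+,r_c]$ and $\JJ_-$ is strictly increasing on $[r_c,\infty)$.

At the horizon $P_+=e^\Theta m_H'=O(H_0)$ and $\theta=O(1/H_0)$, so $\JJ_+\to0$. At infinity $P_-=O(r^{-2})$ by \eqref{mI} and $\theta=O(r^2)$, so $\JJ_-\to0$. Thus $\JJ_+>0>\JJ_-$ at $r_c$. But at $r_c$ we have $\JJ_\pm=\Re(\bar ff')\mp\ep|f|^2$, so $\JJ_+\le\JJ_-$. This is a contradiction.
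\end{proof}

\subsection{Low frequency estimates}\label{s.low}

Let $h=f_H|_{z=0}$. Since $\Im(\bar hh')=a/r_+$, this function has no zeros. Let $h_\pm=r^{p_\pm}(1+O(1/r))$ be the Frobenius solutions at infinity for $z=0$. They are analytic in $\beta$, because $|\Re\beta|<1$, and $[h_+,h_-]=\beta$. Setting $C_\pm=[h,h_\mp]$, we have $h=(C_+h_+-C_-h_-)/\beta$. Here and below, formulas at $\beta=0$ are understood as limits with $(M,e)$ fixed.

Let $\WW$ be the Whittaker function $W_{-ia,\beta/2}(2zr)$. It solves $\rd_r^2\WW=\zeta^2\WW$, and $\WW\sim(2zr)^{-ia}e^{-zr}$ at infinity. Put
\[
d_\pm=\frac{\Gamma(1\mp\beta)}{\Gamma(p_\mp+ia)},\qquad h^\flat=\frac{C_+r^{p_+}-C_-r^{p_-}}\beta,\qquad\WW^\flat=\frac{d_-(2zr)^{p_-}-d_+(2zr)^{p_+}}\beta.
\]
The connection formula \cite[\S13.14]{DLMF} and analyticity in $\beta$ give
\begin{equation}\label{flat}
\|h-h^\flat\|\lss r^{p-1},\qquad\|\WW-\WW^\flat\|\lss(|z|r)^{2-p}\qquad\text{for }R\le r\le C_0/|z|.
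\end{equation}
Finally, let $f_-$ be the solution of \eqref{ode} with the same Cauchy data as $h_-$ at $x=0$. It is entire in $z$.

\begin{lemma}\label{l.low}
We have $C_+\ne0$. Define
\[
\xi=\frac{C_-d_+}{C_+d_-},\qquad W^\flat=C_+d_-(2z)^{p_-}\frac{1-\xi(2z)^\beta}\beta,\qquad S^\flat=-\frac{d_+(2z)^{p_+}}{C_+W^\flat}.
\]
If $c_1$ and $z_0\le c_1$ are small enough, then $W$ has no zero in $\Lambda$. For $z\in\Lambda$ with $|z|\le z_0$,
\begin{gather}
|W^\flat|\gtrsim|z|^{1-p},\qquad W=W^\flat\big(1+O_*(|z|^{1/2})\big),\label{low1}\\
\frac{f_I}W=\frac{f_-}{[f_H,f_-]}+Sf_H,\qquad S=S^\flat+O_*(|z|^p),\qquad|S|\ls|z|^{2p-1},\label{low2}\\
e^{zx}f_I=e^{zr}\WW+O_*(1/r)\qquad\text{for }r\ge R.\label{low3}
\end{gather}
The function $[f_H,f_-]$ is holomorphic and bounded away from zero for $|z|\le z_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the lower bound for $W^\flat$.} Suppose first that $\beta$ is real. Then $h_-$ is real, and $h$ is not a multiple of a real function. So $C_+\ne0$. Moreover $\xi=1+O(\beta)$, and hence $|\xi(2z)^\beta|\le e^{-\beta}$ for small $|z|$.

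Now let $\beta=2i\delta$ with $\delta>0$, so that $a^2-\delta^2=\frac14$. Apply \eqref{current} and \eqref{positive} to $h$, with $z=0$ and $r_c=\infty$. The current $\JJ_+$ increases from $0$ to its limit at infinity, which by \eqref{flat} is
\[
\frac1{2\delta}\big[(a-\delta)|C_+|^2-(a+\delta)|C_-|^2\big].
\]
This limit is therefore positive. So $C_+\ne0$ and $|C_-/C_+|^2<(a-\delta)/(a+\delta)$. We also have $|d_+/d_-|^2=\cosh\pi(a-\delta)/\cosh\pi(a+\delta)$. Together these give
\[
|\xi|^2e^{2\pi\delta}<\frac{j(a-\delta)}{j(a+\delta)},\qquad j(y)=y(1+e^{-2\pi y}).
\]
As $j'>0$ on $(0,\infty)$, the right side is at most $e^{-c'\delta}$ for a uniform $c'>0$. On $\Lambda$ we have $|(2z)^\beta|^2\le e^{2\pi\delta+4c_1\delta}$. For $c_1$ small we conclude, in both cases, that
\begin{equation}\label{ximod}
1-|\xi(2z)^\beta|\gtrsim|\beta|.
\end{equation}
Since $C_+d_-$ is continuous in the parameters and never zero, $|W^\flat|\gtrsim|z|^{1-p}$.

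\emph{Step 2: approximation.} The function $(2zr)^{ia}e^{zr}\WW$ solves \eqref{volI} with $H_0$ replaced by $1$. On the ray starting from $r\ge C_0/|z|$ we have $H_0=1+O(1/r)$. So the two kernels differ by $O(r^{-1}|z|^{-1}|r'|^{-2})$ at the point $r'$ of the ray. Hence the two solutions differ by $O(1/r)$, and so do their $r\rd_r$-derivatives.

This proves \eqref{low3} for $|z|r\ge C_0$. As $x-r=O(\log(2+r))$, it also gives $\|f_I-\WW\|\lss|z|$ at $r=C_0/|z|$. For $R\le r\le C_0/|z|$, variation of constants and \eqref{prop.euler} now give
\begin{equation}\label{approx}
\|f_H-h\|\lss|z|r^{1+p},\qquad\|f_--h_-\|\lss|z|r^{2-p},\qquad\|f_I-\WW\|\lss r^{-1}(|z|r)^{1-p}.
\end{equation}
Indeed, the respective source terms in \eqref{euler} are $O(|z|r)\|h\|$, $O(|z|r)\|h_-\|$ and $O(1/r)\|\WW\|$. The first two are integrated outwards from $R$, using $p<1$ for the second. The third is integrated inwards from $C_0/|z|$. The first two estimates hold for all small complex $z$. The rest of \eqref{low3} follows from the third.

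\emph{Step 3: matching.} We evaluate Wronskians at $r=|z|^{-1/2}$. The $r$-Wronskian of $h^\flat$ and $\WW^\flat$ is $W^\flat$, and that of $\WW^\flat$ and $r^{p_-}$ is $-d_+(2z)^{p_+}$. So \eqref{flat} and \eqref{approx} give
\[
W=W^\flat+O_*(|z|^{\frac32-p}),\qquad[f_I,f_-]=-d_+(2z)^{p_+}+O_*(|z|).
\]
This proves \eqref{low1}. Also $[f_H,f_-]=C_++O(z)$. Expanding $f_I$ in the basis $f_-,f_H$ gives \eqref{low2}, with $S=[f_I,f_-]/([f_H,f_-]W)$.

We now know that $W\ne0$ in $\Lambda$ for small and for large $|z|$. In the remaining range, Proposition~\ref{p.mode} and compactness give $W\ne0$ after $c_1$ is decreased. We then decrease $z_0$ so that $z_0\le c_1$.
\end{proof}

\subsection{The retarded Green's function}

Primed coordinates refer to the source point. Let
\[
T=\tfrac12(t-t'-|x-x'|)=\min(u-u',v-v'),\qquad N=e^{cx'_-/4}.
\]
Then $G=0$ for $T<0$. Let $\rho_<\le\rho_>$ be the numbers $\rho,\rho'$ in increasing order, and define $x_<,x_>$ in the same way. Let $\mathscr C=\rd\Lambda\cap\{|z|\le z_0\}$, oriented upwards, and set
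\[
\TT(\tau)=\frac1{2\pi i}\int_{\mathscr C}e^{2z\tau}S^\flat dz,\qquad
\Psi(\tau,x)=\begin{cases}h(x)\TT(\tau),&\rho\le\tau^{3/4},\\[2pt]\displaystyle\frac1{2\pi i}\int_{\mathscr C}e^{2z\tau}\frac{e^{zr}\WW}{W^\flat}dz,&\rho>\tau^{3/4}.\end{cases}
\]

\begin{prop}\label{p.green}
Regard $G$ as a function of $T$ for given $x,x'$.
\begin{enumerate}[\rm(i)]
\item For all $T\ge0$ we have $|G|\lss N$.
\item For $T\ge1$ we have $\|G\|_{L^2(0,T)}^2\lss N^2T$.
\item For $T\ge2\rho_<$ we have $|G|\lss N(1+T/\rho)^{-p}(1+T/\rho')^{-p}$.
\item There is $\alpha>0$ such that, for large $\tau$ and for $u',v'\ge1$ with $t'\le\tau^{1/4}$,
\[
G=h(x')\Psi(\tau,x)+O(N\rho'^p\tau^{-\alpha}\RR^p).
\]
\end{enumerate}
For fixed parameters with $\beta\neq0$, {\rm(ii)} and {\rm(iii)} hold without logarithms.
\end{prop}

\begin{proof}
The Laplace transform of $G$ in time is $f_H(x_<)f_I(x_>)/W$. Thus
\[
G=\frac1{2\pi i}\int e^{2zT}\mathcal G\,dz,\qquad\mathcal G=e^{z|x-x'|}\frac{f_H(x_<)f_I(x_>)}W,
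\]
where the integral is over a vertical line far to the right. By Lemmas~\ref{l.jost} and \ref{l.low}, $\mathcal G$ is holomorphic in $\Lambda$ and
\begin{equation}\label{resolvent}
|\mathcal G|\lss Ne^{2\sigma\rho_<}|z|^{-1}\min(1,|z|\rho_<)^p\min(1,|z|\rho_>)^{1-p}.
\end{equation}
For large $|z|$, it equals a constant of modulus one times $\frac1{2(z+1)}$, plus $O(Ne^{2\sigma\rho_<}|z|^{-2})$. On the unbounded parts of the contours below, we treat the explicit term by integration by parts; the remainder is absolutely integrable. Taking the line $\Re z=1/(1+T)$ gives (i). (For $T\le1$, invert the explicit term exactly.) Plancherel's theorem on the same line gives (ii).

Let $T\ge2\rho_<$ and move the contour to $\rd\Lambda$. There $|e^{2zT}|e^{2\sigma\rho_<}\le e^{-\sigma T}$, so \eqref{resolvent} gives $|G|\lss N(\rho_</T)^p$. This is (iii) if $T\le\rho_>$.

If $T\ge\rho_>$, choose $\varrho\in[\rho_>,T]$ and insert \eqref{low2} on the part $|z|\le z_0/\varrho$ of the contour. The term containing $f_-$ is holomorphic in this disc. Its contour can therefore be replaced by the vertical segment with the same endpoints, on which $-\Re z\sim1/\varrho$. On that segment its contribution to $\mathcal G$ is $O_*(N\rho_<^p\rho_>^{1-p})$, by \eqref{prop.hor} and \eqref{approx}. Using \eqref{resolvent} on the rest of $\rd\Lambda$, we find
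\begin{equation}\label{Gsing}
G=\frac1{2\pi i}\int_{\mathscr C\cap\{|z|\le z_0/\varrho\}}e^{z(t-t')}Sf_H(x)f_H(x')\,dz+O_*\big(N(\rho_</\varrho)^pe^{-c'T/\varrho}\big)
\end{equation}
for some $c'>0$. Since $|S|\ls|z|^{2p-1}$, the integral is $O_*(N\rho^p\rho'^pT^{-2p})$. The choice $\varrho=\rho_>$ proves (iii). In (ii) and (iii), logarithms entered only through \eqref{prop.euler}.

For (iv), note that $|x'|\le t'$ and $T\sim\tau$. The part of $\rd\Lambda$ with $|z|\ge z_0\tau^{-3/4}$ contributes less than any power of $\tau$. On the remaining part,
\[
e^{-zt'}f_H(x')=h(x')+O_*(|z|t'\rho'^p).
\]
If $\rho\le\tau^{3/4}$, use \eqref{Gsing} with $\varrho=\tau^{3/4}$. Insert $t=2\tau+|x|$, the estimate $e^{z|x|}f_H(x)=h(x)+O_*(|z|\rho^{1+p})$, and \eqref{low2}. The error is $O_*\big(N\rho'^p\RR^p(\tau^{-1/4}+\tau^{p-1})\big)$.

If $\rho>\tau^{3/4}$, the integrand is $e^{2z\tau}\cdot e^{zx}f_I(x)\cdot e^{-zt'}f_H(x')/W$. By \eqref{low1} and \eqref{low3}, the error is $O_*(N\rho'^p\tau^{-p-1/2})$. This suffices, because $\RR^p\gtrsim\tau^{-p-1/4}$ in this region.
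\end{proof}

\begin{lemma}\label{l.profile}
Fix the parameters. Then $|\Psi|\ls\RR^p$ and $|\TT'|\ls\tau^{-1-2p}$. Moreover, $\Psi$ has the asymptotics claimed for $r\phi$ in Theorem~\ref{thm1}{\rm(ii)}, with non-zero constants $\mathfrak c,\mathfrak c'$.
\end{lemma}

\begin{proof}
The bound on $\TT'$ follows from $|S^\flat|\ls|z|^{2p-1}$. It allows us to replace $\tau$ by $v$ when $r$ is bounded. We use Hankel's formula on the two infinite rays that prolong $\mathscr C$:
\[
\frac1{2\pi i}\int e^{2z\tau}(2z)^y\,dz=\frac{\tau^{-1-y}}{2\Gamma(-y)}.
\]
Prolonging $\mathscr C$ costs an exponentially small error. Note also that $r^{ia}e^{zr}\WW\to(2z)^{-ia}$ as $r\to\infty$. Let $k_1=-\beta d_+/(2C_+^2d_-)$ and $k_2=\beta/(2C_+d_-)$.

\emph{The case $a>\frac12$.} By \eqref{ximod}, which holds on the whole of both rays, we may expand $(1-\xi(2z)^\beta)^{-1}$ in a geometric series. This gives, up to exponentially small errors,
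\[
\TT=k_1\sum_{n\ge1}\frac{\xi^{n-1}\tau^{-1-n\beta}}{\Gamma(-n\beta)},\qquad\lim_{r\to\infty}r^{ia}\Psi=k_2\sum_{n\ge0}\frac{\xi^n\tau^{-p_++ia-n\beta}}{\Gamma(p_-+ia-n\beta)}.
\]

\emph{The case $a=\frac12$.} Here $W^\flat=-C_+d_-(2z)^{1/2}(\log2z+\xi_1)$ for a constant $\xi_1$, and $S^\flat=C_+^{-2}(\log2z+\xi_1)^{-1}$. Rescale $z$ by $\tau$ and expand in powers of $1/\log\tau$. By Hankel's formula and its $y$-derivative at $y=0$,
\[
\TT=\frac{1+O(1/\log\tau)}{2C_+^2\,\tau\log^2\tau},\qquad\lim_{r\to\infty}r^{ia}\Psi=\frac{\tau^{-\frac12+ia}\,(1+O(1/\log\tau))}{2C_+\log\tau}.
\]
In both of these cases $|h\TT|\ls\rho^{1/2}/\tau$ for $\rho\le\tau$, and $|e^{zr}\WW/W^\flat|\ls\min(r,1/|z|)^{1/2}$. Hence $|\Psi|\ls\RR^{1/2}$.

\emph{The case $a<\frac12$.} We drop the term $\xi(2z)^\beta$ from $W^\flat$. This gives $\TT=k_1\tau^{-2p}/\Gamma(-\beta)+O(\tau^{-2p-\beta})$. For $\rho>\tau^{3/4}$, it changes $\Psi$ by
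\[
O\big(\tau^{-p-\beta}\min(1,r/\tau)^{1-p}\big)=O(\tau^{-3\beta/4}\RR^p).
\]
The integral representation of the confluent hypergeometric function \cite[\S13.4]{DLMF} reads
\[
(2z)^{-p_-}e^{zr}\WW=\frac{r^p}{\Gamma(p_-+ia)}\int_0^\infty e^{-2z\tau}\tau^{-p+ia}(\tau+r)^{-p-ia}d\tau.
\]
So for $\rho>\tau^{3/4}$ the main term of $\Psi$ is $k_2\,r^p\tau^{-p+ia}(\tau+r)^{-p-ia}/\Gamma(p_-+ia)$. In this region $h=\beta^{-1}C_+r^p(1+O(r^{-\beta}))$ and $\tau+r=v+O(\log2v)$. Moreover,
\[
\frac{C_+}\beta\cdot\frac{k_1}{\Gamma(-\beta)}=\frac{k_2}{\Gamma(p_-+ia)}.
\]
Both regions therefore give formula (a) with $\mathfrak c=k_1/\Gamma(-\beta)$. The bound $|\Psi|\ls\RR^p$ follows.
\end{proof}

\subsection{Weighted estimates for the Duhamel integral}\label{s.duhamel}

\begin{lemma}\label{l.duhamel}
Let $\FF$ be supported in $[1,\infty)^2$.
\begin{enumerate}[\rm(i)]
\item There is $n_0$ such that $|\FF|\le(v/\tau)^{1-p}\RR^p\mu$ implies $|G*\FF|\ls\log^{n_0}(2\tau)\,\RR^p$.
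\item Fix parameters with $a<\frac12$, and let $1-p<s<\frac12$. Then $|\FF|\le\RR^s\mu$ implies $|G*\FF|\ls\RR^s$.
\end{enumerate}
Both statements remain true if $e^{cx}$ is replaced by $e^{cx/2}$ in the definition of $\mu$.
\end{lemma}

\begin{proof}
Only sources with $T\ge0$ contribute. For fixed $x'$, the sum $T+\tau'$ is constant and at most $\tau$. If $\tau$ is bounded, both claims follow from Proposition~\ref{p.green}(i), so let $\tau$ be large.

The factor $N$ is absorbed by the decay of $\mu$. The region $x'\le-\tau/20$ contributes an exponentially small amount, which is acceptable because $\RR\gtrsim\tau^{-2}$. We divide the remaining sources into three regions:
\[
\mathrm I=\{|x'|\le\tfrac\tau{20},\ \tau'\le\tfrac\tau{20}\},\qquad\mathrm{II}=\{|x'|\le\tfrac\tau{20},\ \tau'\ge\tfrac\tau{20}\},\qquad\mathrm{III}=\{x'\ge\tfrac\tau{20}\}.
\]

(i) We ignore powers of $\log\tau$. The bound in Proposition~\ref{p.green}(iii) then holds for all $T\ge0$. The source has size $\rho'^p\tau'^{-1}v'^{1-2p}\mu$.

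In I we have $T\sim\tau$, and so $|G|\lss N\rho'^p\RR^p$. As $\rho'\le v'$, the contribution is $\lss\RR^p\iint_{\rm I}N\rho'\tau'^{-1}d\tau'd\mu\lss\RR^p$.

In II the source is $\ls\rho'^p\tau^{-2p}\mu$. We use
\[
\Big(1+\frac T\rho\Big)^{-p}\ls\Big(\frac\rho v\Big)^p\Big(\frac\tau{1+T}\Big)^p,\qquad\Big(1+\frac T{\rho'}\Big)^{-p}\le\Big(\frac{\rho'}{1+T}\Big)^{1-p}.
\]
The contribution is $\lss\RR^p\iint_{\rm II}N\rho'(1+T)^{-1}dT\,d\mu\lss\RR^p$.

In III the source has density $\ls u'^{-1}v'^{-1-p}$. If $\rho\ge\tau/40$, we use $|G|\lss1$ and obtain $\tau^{-p}\sim\RR^p$. Otherwise $T=v-v'$ and $v'\sim\tau$. The contribution is then $\lss\tau^{-1-p}\int_0^\tau(\rho/T)^pdT\ls\RR^p$.

(ii) We now use Proposition~\ref{p.green}(ii) and (iii) without logarithms. Note that $\RR\sim\tau^{-2}\min(\rho,\tau)$.

Region I contributes $\ls\RR^p\iint_{\rm I}N\rho'^{p+s}\tau'^{-2s}d\tau'd\mu\ls\RR^p\tau^{p-s}\le\RR^s$.

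In II we have $\int_0^\tau|G|\,dT\ls N\rho_<^p\min(\rho_>,\tau)^{1-p}$, because $p>\frac12$. Since $1-p<s<p$, integration against $\tau^{-2s}\rho'^s\mu$ gives $\ls\tau^{-2s}\min(\rho,\tau)^s$.

In III the source has density $\ls\rho'^{-2}\tau'^{-s}$, and $\int_0^\tau|G|^2dT\ls\min(\rho,\tau)$. By the Cauchy--Schwarz inequality in $T$, the contribution is $\ls\tau^{-\frac12-s}\min(\rho,\tau)^{\frac12}\ls\RR^s$.
\end{proof}

\subsection{Control of the geometry by the mass and the charge}\label{s.geom}

We return to \eqref{EMCSF}. Call a function $\eta$ on $[1,\infty)$ a \emph{rate} if it decreases to zero and $\tau\eta(\tau)$ is non-decreasing and at least $1$. In this section and the next, we consider a solution on $[1,v_f]^2$ such that
\begin{equation}\label{hyp}
|\varpi-M|+|Q-e|\le\eta(\tau)
\end{equation}
for a rate $\eta$ and some $(M,e)\in\mathcal K$. Constants may depend on $\eta,\mathcal K,q,R,r_*$ and on an upper bound for $\|\psi_0\|_{\rm data}$. They do not depend on $v_f$.

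\begin{prop}\label{p.geom}
Under \eqref{hyp},
\begin{gather*}
|\kappa-1|\ls\eta(v),\qquad|r/r_0-1|+|\Omega^2-4H_0(r_0)|\ls\eta(\tau),\\
|E-E_0|+|V-V_0|\ls\eta(\tau)w,\qquad|b|\ls\eta(\tau)/\rho.
\end{gather*}
For $x\le0$ we also have $|\nu|\ls e^{cx}$, and $\kappa K\ge2c$ once $v$ exceeds a uniform constant.
\end{prop}

\begin{proof}
In \eqref{e.mass}, write $Q\,\rd Q=\frac12\rd(Q^2-e^2)$ and integrate by parts. Since $r$ is monotone along null rays, we obtain
\begin{equation}\label{flux}
\int\frac{r^2}\kappa|D_v\phi|^2dv\ls\eta(\tau_1),\qquad\int\frac{r^2}\gamma|D_u\phi|^2du\ls\eta(\tau_1)
\end{equation}
on any null segment contained in $\{\tau\ge\tau_1\}$.

\emph{Step 1: the region $x\ge0$.} Here $H\sim1$ and $r\gtrsim\rho$. Integrate \eqref{e.geom} from $\Gamma_R$ and use \eqref{flux}. This gives $0\le\log\gamma\ls\eta(u)$. Splitting the ingoing ray at $u=v/2$, it also gives $0\le\log\kappa\ls1/v+\eta(v/2)\ls\eta(v)$. Thus $\rd_vr=(1+O(\eta(u)))H_0(r)$, and so $|r-r_0|\ls\eta(u)\rho$. The estimates for $\Omega^2,E,V$ follow.

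Next integrate $D_u\phi$ from the outgoing initial cone. By the Cauchy--Schwarz inequality and the same splitting,
\begin{equation}\label{phiGamma}
|\phi|(v,v)\ls v^{-1/2}+\eta(v/2)^{1/2}\ls\eta(v)^{1/2}.
\end{equation}

\emph{Step 2: the red-shift for $x\le0$.} Let $y(v)=\sup_{u\ge v}|Y|$. Integration from $\Gamma_R$ gives $|\phi|\ls1+y$. So \eqref{e.red}, \eqref{flux} and Gr\"onwall's inequality bound $y$ on each bounded interval of $v$.

Let $\delta_1>0$ be small, so that $\rd_rH_0\ge8c$ on $[r_+-\delta_1,R]$. We have $0<H=H_0(r)+O(\eta(v))$ along each ingoing ray from $\Gamma_R$. Hence there is $v_0$, depending on $\delta_1$, such that for $v\ge v_0$
\[
r>r_+-\delta_1,\qquad K\ge4c,\qquad|Q|\le|e|+1,\qquad H\gtrsim\delta_1\ \text{ where }r\ge r_++\delta_1.
\]
Integrate $D_u\phi$ from $\Gamma_R$. Use \eqref{flux} and $\gamma\,du=|dr|/H$ where $r\ge r_++\delta_1$, and use the bound by $y$ elsewhere. With \eqref{phiGamma}, this gives
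\[
|\phi|\le C(\delta_1)\eta(v)^{1/2}+2\delta_1r_*^{-1}y(v).
\]
Insert this into \eqref{e.red}, and estimate the term $D_v\phi$ by the Cauchy--Schwarz inequality and \eqref{flux}. The kernel $\kappa e^{-4c\int\kappa}$ has integral at most $1/4c$. So we can fix $\delta_1$ so small that, for $v_0\le v_1\le v$,
\[
|Y|(u,v)\le e^{-4c\int_{v_1}^v\kappa\,dv'}y(v_1)+C\eta(v_1)^{1/2}+\tfrac14\sup_{[v_1,v]}y.
\]
The choice $v_1=v_0$ shows that $y$ is bounded. Since $\rd_u\log\kappa=\nu|Y|^2/r$, we have $|\log\kappa|\ls y^2$, and hence $\kappa\gtrsim1$. The choice $v_1=v/2$, together with $\eta(v/2)\le2\eta(v)$, then gives $y\ls\eta^{1/2}$. Therefore $|\kappa-1|\ls\eta(v)$. After increasing $v_0$, we have $\kappa K\ge2c$ for $v\ge v_0$.

\emph{Step 3: the metric for $x\le0$.} For $v\ge v_0$,
\[
\rd_v(r-r_0)=H_0(r)-H_0(r_0)+O(\eta(v)).
\]
We integrate this towards the past from $\Gamma_R$. Because $\rd_rH_0\ge8c$, we obtain $|r-r_0|\ls\eta(v)$. Next,
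\[
|\nu|(u,v)=H(u,u)\exp\Big(-\int_v^u\kappa K\,dv'\Big).
\]
Comparison with the same formula on Reissner--Nordstr\"om gives $\big||\nu|-H_0(r_0)\big|\ls\eta(v)(1+|x|)e^{2cx}$. For $v\le v_0$ the formula gives $|\nu|\ls e^{2cx}$, which suffices. The estimates for $\Omega^2,E,V$ follow. The estimate for $b$ follows from \eqref{gauge}.
\end{proof}

\subsection{Decay of the scalar field}\label{s.decay}

Write $P=(\varpi,Q)$.

\begin{lemma}\label{l.transport}
Assume \eqref{hyp}. Let $\mathfrak w=\log^n(2\tau)\RR^s$, with $n\ge0$ and $s$ in a compact subset of $(\frac14,1)$. Suppose that $|\psi|\le X\mathfrak w$, where $X\ge\|\psi_0\|_{\rm data}$. Then
\begin{equation}\label{transport}
|D_v\psi|\ls X\frac\tau{\rho v}\mathfrak w,\qquad|D_u\psi|\ls Xe^{cx}\mathfrak w\ \ (x\le1),\qquad|\FF|\ls X\eta(\tau)\mathfrak w\mu.
\end{equation}
The same holds if both the assumption and the conclusion are restricted to $\{\tau\le\tau_1\}$. If $n=0$, then also
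\begin{gather}
|\rd_vP|\ls X^2\frac\tau{\rho v}\RR^{2s}\ \ (x\ge0),\qquad|\rd_uP|\ls X^2e^{cx}\RR^{2s}\ \ (x\le0),\label{dP}\\
|P(u,v)-P(v_1,v_1)|\ls X^2(\tau^{1-4s}+\tau^{-2s})\qquad\text{for }\tau\le v_1\le v_f.\label{Pconv}
\end{gather}
\end{lemma}

\begin{proof}
On the initial cones $|D_v\psi|\ls Xv^{-2}$ and $|D_u\psi|\ls Xe^{-cu}$. By \eqref{e.wave} and Proposition~\ref{p.geom},
\[
|D_uD_v\psi|+|D_vD_u\psi|\ls Xw\mathfrak w.
\]
We integrate from the initial cones. The integral $\int_1^uw\RR^sdu'$ is $\ls v^{-2}u^{1-s}$ for $u\le v/2$, and $\ls\rho^{s-1}v^{-2s}$ otherwise. For $x\le1$ we have $\int_1^vw\RR^sdv'\ls e^{cx}v^{-2s}$. This gives the first two estimates in \eqref{transport}. The third follows from \eqref{e.source}, since the terms with derivatives of $\chi$ are supported in $\tau\le2$.

If $n=0$, then \eqref{e.red} gives $|Y|\ls Xv^{-2s}$ for $x\le0$. Now \eqref{dP} follows from \eqref{e.Q} and \eqref{e.mass}, using $r^2|D_u\phi|^2/\gamma=|\nu|H|Y|^2$. For \eqref{Pconv}, integrate along a null ray to $(\tau,\tau)$ and then along $\Gamma_R$.
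\end{proof}

\begin{prop}\label{p.decay}
Assume \eqref{hyp}.
\begin{enumerate}[\rm(i)]
\item If $\eta(\tau)\log^{n_0}\tau\to0$, then $|\psi|\ls\|\psi_0\|_{\rm data}\log^{n_0}(2\tau)\,\RR^p$.
\item For fixed parameters with $a<\frac12$, and for $\max(\frac14,1-p)<s<\frac12$, we have $|\psi|\ls\|\psi_0\|_{\rm data}\RR^s$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $v_f<\infty$. Integrating \eqref{e.wave} twice gives $|\psi|\ls\|\psi_0\|_{\rm data}+\iint w|\psi|$, where the integral is over the past of the point. As $w$ is integrable in $x$, Gr\"onwall's inequality in $\tau$ gives $|\psi|\le C(\tau_1)\|\psi_0\|_{\rm data}$ on $\{\tau\le\tau_1\}$, for every $\tau_1\ge2$.

For (i), let $X=\|\psi_0\|_{\rm data}+\sup|\psi|/(\log^{n_0}(2\tau)\RR^p)$. Apply \eqref{transport} first on $\{\tau\le\tau_1\}$ and then on the whole square. We get
\[
|\FF|\ls\Big(C(\tau_1)\|\psi_0\|_{\rm data}+X\sup_{\tau\ge\tau_1}\eta(\tau)\log^{n_0}(2\tau)\Big)\RR^p\mu.
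\]
By \eqref{e.duhamel} and Lemma~\ref{l.duhamel}(i), $X$ is bounded by a constant times the bracket. For $\tau_1$ large, the second term is absorbed. Part (ii) is proved in the same way, with the weight $\RR^s$ and Lemma~\ref{l.duhamel}(ii).
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
\emph{Step 1: a polynomial rate.} Let $\eta_0(\tau_1)$ be the supremum in Definition~\ref{def.settle}. Then \eqref{hyp} holds with the rate
\[
\eta(\tau)=\tau^{-1}+\sup_{\tau_1\ge1}\min(1,\tau_1/\tau)\,\eta_0(\tau_1).
\]
This rate decays faster than all powers of $1/\log\tau$ if $\eta_0$ does. So one of the two parts of Proposition~\ref{p.decay} applies, and $|\psi|\ls\RR^s$ for all $s<\frac12$. By \eqref{Pconv}, the hypothesis \eqref{hyp} now holds with $\eta=C_\ep\tau^{-1+\ep}$ for every small $\ep>0$. In the gauge \eqref{gauge} with $v_f=\infty$, Proposition~\ref{p.decay}(i) and \eqref{transport} give
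\begin{equation}\label{Fbound}
|\FF|\ls_\ep\tau^{-1+\ep}\RR^p\mu.
\end{equation}

We can also identify the exterior. We have $\Omega^2\ls e^{cx}$ for $x\le0$, and $\inf r>r_*$. So the extension principle shows that $\{u=\infty\}$ is a regular null hypersurface of the development. On it $r\le R$, while $r\to\infty$ on every earlier cone. It is therefore the event horizon. Null infinity is complete because $\gamma\sim1$ for $x\ge0$.

\emph{Step 2: the tail.} Define
\begin{equation}\label{Idef}
\II=\iint h(x)\,\FF\,dt\,dx.
\end{equation}
By \eqref{Fbound}, $|\FF|\ls v^{p-1}(v/\tau)^{1-p}\RR^p\mu$. If $t\ge L$, then either $v\ge L/3$ or $x\le-L/3$. It follows that, for small $\ep$,
\[
\iint_{t\ge L}e^{cx_-/4}\rho^{p+\ep}|\FF|\,dt\,dx\ls L^{p-1+2\ep}.
\]
In particular, \eqref{Idef} converges.

Split the integral \eqref{e.duhamel} at $t'=\tau^{1/4}$. By Lemma~\ref{l.duhamel}(i), with the weight $e^{cx/2}$, the later part is $\ls\tau^{(p-1)/4}\log^{n_0}(2\tau)\RR^p$. To the earlier part we apply Proposition~\ref{p.green}(iv). After decreasing $\alpha$, we obtain
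\begin{equation}\label{tail}
\psi=\II\,\Psi+O(\tau^{-\alpha}\RR^p).
\end{equation}
Lemma~\ref{l.profile} now gives (ii), and also $|\psi|\ls\RR^p$. The rest of (i) follows from \eqref{Pconv} with $s=p$, and from Proposition~\ref{p.geom} with $\eta=C/\tau$.

\emph{Step 3: the horizon.} Let $h_1=h'+iah/r_0$, so that $D^0_uh_1=(iE_0-V_0)h$. Put $Z=D_v\psi-\II\,\TT(v)h_1$. For $x\le v^{1/2}$, we combine \eqref{e.wave}, \eqref{tail}, Proposition~\ref{p.geom} and the bound on $\TT'$. They give
\[
|D_uZ|\ls v^{-2p-\alpha}\rho^{p+\ep}w,
\]
which is integrable in $x$. At $x=v^{1/2}$, \eqref{transport} gives $|Z|\ls v^{-2p-(1-p)/2+\ep}$. So $Z=O(v^{-2p-\alpha})$ for $x\le0$, with a smaller $\alpha$. Finally, $h_1/h\to2ia/r_+$ as $x\to-\infty$, and $\lambda=O(1/v)$ on $\mathcal H^+$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\dd_0\in\mathcal S$ have final parameters $P_\infty$. By Theorem~\ref{thm1}, its solution satisfies $|P-P_\infty|\le B\tau^{-1/2}$ for some $B$. Let $\mathcal K$ be a small closed ball around $P_\infty$. For $\dd$ near $\dd_0$, call $v_f$ \emph{good} if the solution exists on $[1,v_f]^2$ and satisfies there
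\[
P_f:=P(v_f,v_f)\in\mathcal K,\qquad|P-P_f|\le(2B+1)\tau^{-1/2}.
\]
If $v_f$ is good, then \eqref{hyp} holds with $(M,e)=P_f$. Proposition~\ref{p.decay}(i) and \eqref{Pconv} give
\begin{equation}\label{improved}
|P-P_f|\le C_2\tau^{-3/4},
\end{equation}
where $C_2$ does not depend on $\dd$ or $v_f$.

Choose $\tau_1$ with $C_2\tau_1^{-1/4}\le\frac12$. Let $\ep_1$ be much smaller than $\tau_1^{-1/2}$, than the radius of $\mathcal K$, and than the value of $\inf r-r_*$ for $\dd_0$. By \eqref{dP} and the bound $|\nu|\ls e^{cx}$, we can choose $v_1>\tau_1$ such that $(B+C_2)v_1^{-1/2}\le\ep_1$ and such that, for every good $v_f\ge v_1$:
\begin{itemize}
\item $P$ varies by at most $\ep_1$ on each outgoing ray in $\{u\le\tau_1,\ v\ge v_1\}$;
\item $P$ and $r$ vary by at most $\ep_1$ on each ingoing ray in $\{v\le\tau_1,\ u\ge v_1\}$.
\end{itemize}
By Cauchy stability, if $\dd$ is close enough to $\dd_0$, then $v_1$ is good. We may also assume that $(P,r)$ is within $\ep_1$ of its unperturbed value on $[1,v_1]^2$.

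Now let $v_f\ge v_1$ be good. Comparing values at $(v_1,v_1)$ gives $|P_f-P_\infty|\le2\ep_1$. For $\tau\le\tau_1$ we deduce $|P-P_f|\le B\tau^{-1/2}+4\ep_1$. For $\tau\ge\tau_1$, \eqref{improved} gives $|P-P_f|\le\frac12\tau^{-1/2}$. So both conditions are strictly improved.

Moreover, $r$ stays away from $r_*$, and $\lambda$ and $\Omega^2$ are bounded. The extension principle and continuity therefore show that every $v_f\ge v_1$ is good. By \eqref{improved}, $P_f$ converges as $v_f\to\infty$, and the solution settles down at a polynomial rate. Hence $\dd\in\mathcal S$.

The uniform estimates follow from Proposition~\ref{p.decay}(i) and \eqref{Pconv}. Together with Cauchy stability, they imply that the final parameters are continuous.
\end{proof}

\subsection{Genericity of the tail: proof of Theorem \ref{thm3}}\label{s.generic}

By Theorem~\ref{thm2}, the bound \eqref{Fbound} is locally uniform on $\mathcal S$. By Cauchy stability and dominated convergence, $h$, $b$ and $\FF$ depend continuously on $\dd$ on compact sets. Hence the integral \eqref{Idef} is continuous on $\mathcal S$, and $\{\II\ne0\}$ is open. To prove density, let $\dd\in\mathcal S$ with $\II=0$, and fix a small $\ep>0$.

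\emph{Step 1: the perturbation.} Regard $h$ as a function of the radius. Let $r_L=r(1,L)$ and $A_L=\|h\|(r_L)$. Since $[h,h_-]=C_+\neq0$, we have $A_L\gtrsim L^p$. Equation \eqref{euler} with $z=0$ gives
\begin{equation}\label{hgrowth}
\|h\|(r)\ls A_L(r/r_L)^{p+\ep}\qquad\text{for }r\ge r_L/4.
\end{equation}
Along a sequence $L\to\infty$, the functions $y\mapsto h(r_Ly)/A_L$ converge on $[1,2]$ to a non-zero solution $h_\infty$ of $y^2h_\infty''+a^2h_\infty=0$. Since $y^{ia}$ does not solve this equation, there is $\Xi\in C_c^\infty((1,2))$ with
\[
J:=\int_1^2h_\infty(y)\,y^{-ia}\,\Xi'(y)\,dy\ne0.
\]
Replace $\psi_0$ by $\psi_0+\varkappa\,r_L^{-1}\Xi(r/r_L)$, and mark the quantities of the new solution with a tilde. The perturbation has norm $O(\varkappa)$, uniformly in $L$. For small $\varkappa>0$, the new data therefore lie in $\mathcal S$, with estimates that are uniform in $L$. We show that $\tilde\II\ne0$ for large $L$ in the sequence.

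The two solutions agree on $[1,L]^2$ up to gauge. So their final parameters differ by $O(L^{-1+\ep})$. For large $L$ it follows that $|\tilde p-p|\le\ep$ and, by variation of constants,
\begin{equation}\label{hdiff}
\|\tilde h-h\|\ls L^{-1+\ep}\rho^{p+2\ep}\qquad\text{for }x\ge0.
\end{equation}
On the square we have $\tilde\psi=e^{i\vartheta}\psi$. After multiplying $\tilde\psi$ by a constant phase, we may assume that $\vartheta(1,L)=0$. By \eqref{gauge} and Proposition~\ref{p.geom}, $|\rd_u\vartheta|\ls u^{-1+\ep}/\rho$ on $\{v=L\}$. Thus $|\vartheta|\ls L^{-1+2\ep}$ there.

We now compare $\frac12\II=\iint h\FF\,du\,dv$ with $\frac12\tilde\II$, one region at a time.

\emph{Step 2: the square $[1,L]^2$.} For any function $f$,
\[
h\,\PP f=\rd_u\rd_v(hf)-\rd_u\big((h'-iah/r_0)f\big)+\rd_v(h_1f).
\]
Moreover $h'-iah/r_0=O(e^{cx})$ for $x\le0$. Hence
\[
\iint_{[1,L]^2}h\FF\,du\,dv=\int_1^L\chi(u)(h_1\psi)(u,L)\,du+O(L^{-1+C\ep}),
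\]
and the same formula holds for the perturbed solution. We have $\int_1^L\rho^{p-1+2\ep}|\psi|(u,L)\,du\ls L^{C\ep}$. By \eqref{hdiff} and the bound on $\vartheta$, the two integrals differ by $O(L^{-1+C\ep})$. This is $o(A_L/L)$.

\emph{Step 3: large $u$.} Fix a large number $U$. Consider the part of the exterior outside the square. By \eqref{Fbound}, the region $u\ge v/2$ contributes $O(L^{-1+C\ep})$ to each integral. In the region $\{v\ge L,\ U\le u\le v/2\}$ we have $|\FF|+|\tilde\FF|\ls u^{-5/4}v^{-2}$. By \eqref{hgrowth} and \eqref{hdiff}, this region contributes $O(U^{-1/4}A_L/L)$.

\emph{Step 4: the strip $\{u\le U,\ v\ge L\}$.} Here $\FF=\chi'(u)D_v\psi+\chi(u)\PP\psi$. In this step $o(1)$ refers to the limit $L\to\infty$ and is uniform in the strip.

We have $D_v\psi=O(v^{-2})$, $b=O(v^{-1})$ and $V=O(v^{-3})$. Each of $\kappa$, $H$ and $r/v$ equals $1+o(1)$. By \eqref{e.geom}, \eqref{e.Q} and \eqref{gauge}, the quantities $\gamma$, $Q$ and $(v/L)^{ia}\psi$ differ by $o(1)$ from their values at $(u,L)$. Integrating \eqref{e.wave} from $u=1$ and using \eqref{e.source}, we find
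\[
\FF=\chi'(u)D_v\psi(1,v)+v^{-2}(v/L)^{-ia}\big(\Phi(u)+o(1)\big),
\]
where
\[
\Phi(u)=i\chi'(u)\int_1^u(q\gamma Q\psi)(u',L)\,du'+i\chi(u)\big((q\gamma Q-a)\psi\big)(u,L).
\]
The same holds for the perturbed solution. Since $\Phi$ only involves values on $\{v=L\}$, we have $\tilde\Phi=\Phi+o(1)$. By \eqref{hgrowth} and \eqref{hdiff}, the contributions of these terms differ by $o(A_L/L)$.

In the first term of $\FF$ we change variables from $v$ to $r$. Its contribution is
\[
e^{i\vartheta_L}\int_{r_L}^\infty h(r)(r/r_L)^{-ia}\,\rd_r\psi_0\,dr+o(A_L/L),
\]
where the real constant $\vartheta_L$ is the same for both solutions. The two contributions therefore differ by $e^{i\vartheta_L}\varkappa JA_L/L+o(A_L/L)$.

Adding Steps 2--4 and recalling that $\II=0$, we obtain
\[
\tfrac12|\tilde\II|\ge\big(\varkappa|J|-CU^{-1/4}-o(1)\big)\frac{A_L}L.
\]
The right side is positive if we choose first $U$ and then $L$ large. As $\varkappa$ can be arbitrarily small, this proves density.\qed

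\subsection{Proof of Corollary \ref{cor}}

We use the following special case of the stability and instability theorems of \cite{V18}. Consider smooth characteristic data on an ingoing cone and an affine complete event horizon, with $\nu<0$. Assume that along the horizon $r\to r_+$ and $Q\to e$, with $0<|e|<r_+$. Assume also that, in the parameter $v$ for which $\kappa=1$ on the horizon,
\[
|\phi|+|D_v\phi|\ls v^{-s},\qquad\int_v^\infty|D_v\phi|^2dv'\gtrsim v^{-s'},\qquad\text{where }s\ge1,\quad2s-1\le s'<2s.
\]
Then a non-empty Cauchy horizon emanates from timelike infinity. Near timelike infinity, the curvature component $\mathrm{Ric}(\Omega^{-2}\rd_v,\Omega^{-2}\rd_v)$ is unbounded along each outgoing ray that reaches it.

We check these assumptions. By Proposition~\ref{p.geom}, $\kappa=1+O(1/v)$ on $\mathcal H^+$, so the two parameters differ by $O(\log v)$. In a regular ingoing coordinate, $|\nu|$ grows exponentially along $\mathcal H^+$, because $\kappa K\ge2c$. Hence $\mathcal H^+$ is affine complete. Also $|e|<M<r_+$.

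Theorem~\ref{thm1} gives the upper bound with $s=2p$. If $\II\ne0$, parts (ii) and (iii) of that theorem give
\[
\int_v^\infty|D_v\phi|^2dv'\gtrsim v^{1-2s}(\log v)^{-4}.
\]
In case (b) we use here that the series is a continuous periodic function of $\log v$, whose first Fourier coefficient is non-zero. So the lower bound holds with $s'=2s-\frac12$. The last sentence of the corollary follows from Theorems~\ref{thm2} and \ref{thm3}.\qed

\end{document}
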